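\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_{a}}
\newcommand{\fa}{\mathfrak{a}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{Failure of the projective formal principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that two smooth complex projective varieties have isomorphic formal completions along smooth subvarieties. The projective formal principle asserts that the subvarieties then have biholomorphic neighborhoods. We show that this is false, even for free rational curves on rational varieties defined over a number field. The proof rests on an invariant function for a family of Nagata actions which extends from a hyperplane formally but not analytically. We also give a counterexample in dimension three, along elliptic curves with trivial normal bundle.
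\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold and let $A \subset X$ be a compact connected submanifold. Two such pairs $(X,A)$ and $(X',A')$ are \emph{formally equivalent} if the formal completions of $X$ along $A$ and of $X'$ along $A'$ are isomorphic. They are \emph{analytically equivalent} if there is a biholomorphism from a neighborhood of $A$ to a neighborhood of $A'$ which carries $A$ onto $A'$. The pair $(X,A)$ satisfies the \emph{formal principle} if every pair formally equivalent to it is analytically equivalent to it. The purpose of this paper is to decide whether formal equivalence implies analytic equivalence when both $X$ and $X'$ are projective.

The formal principle is known under negativity hypotheses on the normal bundle (\cite{Gra62}, \cite{HR64}) and under positivity hypotheses (\cite{Gri66}, \cite{CG81}, \cite{Hir81}). It does not hold in general. \cite{Arn76} used small divisors to construct neighborhoods of an elliptic curve which are formally but not analytically linearizable, and \cite{LTV} found large families of inequivalent neighborhoods in a single formal class. These examples are obtained by analytic gluing, which provides only a germ of a surface and no projective model.

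\subsection{The projective formal principle}

From the point of view of algebraic geometry the natural statement is the following one.

\begin{definition}
Let $X$ be a smooth projective variety and let $A \subset X$ be a smooth subvariety. We say that $(X,A)$ satisfies the \emph{projective formal principle} if every formally equivalent pair $(X',A')$ with $X'$ smooth and projective is analytically equivalent to $(X,A)$.
\end{definition}

This version was studied by Pereira and Thom, who proved it for smooth curves with trivial normal bundle on projective surfaces (\cite{PT21}). That is a case in which the unrestricted principle fails, so projectivity makes a real difference. We do not know of an earlier example in which the projective formal principle fails.

There is a second reason to expect a positive answer when $A$ moves freely. Hirschowitz conjectured that the formal principle holds whenever $A$ is unobstructed and has globally generated normal bundle (\cite{Hir81}, see also \cite{Hwa19}). The basic case is that of a \emph{free} rational curve, that is, a smooth rational curve with globally generated normal bundle. \cite{Hwa19} proved that a general member of any family of free rational curves satisfies the formal principle. On a projective variety one might hope to reach the remaining members as well, since the equivalence relation generated by the curves then has algebraic leaves.

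\subsection{Main results}

Our main theorem shows that the two hypotheses, projectivity and freeness, do not suffice even when they are imposed together.

\begin{theorem} \label{intro:free}
For every $n \geq 22$ there are smooth projective rational varieties $X_{0}, X_{1}$ of dimension $n$ and smooth rational curves $A_{i} \subset X_{i}$, all defined over $\QQ(\sqrt{-1})$, with the following properties.
\begin{enumerate}
\item Both curves have normal bundle $\OO(1) \oplus \OO^{\oplus n-2}$. In particular they are free and unobstructed.
\item The pairs $(X_{0},A_{0})$ and $(X_{1},A_{1})$ are formally equivalent.
\item The pairs $(X_{0},A_{0})$ and $(X_{1},A_{1})$ are not analytically equivalent.
\end{enumerate}
\end{theorem}

Thus the projective formal principle is false, and the generality assumption in Hwang's theorem cannot be removed by restricting to projective varieties. Statement (3) excludes every biholomorphism, and not only those which approximate a given formal isomorphism.

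If the curve is not required to move, then there is an example in much smaller dimension. It shows that the theorem of Pereira and Thom does not extend to threefolds.

\begin{theorem} \label{intro:threefold}
There are smooth projective threefolds $X_{0}, X_{1}$ and smooth elliptic curves $A_{i} \subset X_{i}$ with trivial normal bundles such that $(X_{0},A_{0})$ and $(X_{1},A_{1})$ are formally equivalent but not analytically equivalent.
\end{theorem}

\begin{remark}
We do not decide the projective formal principle for surfaces. We also make no claim that the bound $22$ is optimal, or that the varieties in Theorem \ref{intro:free} can be chosen to be Fano.
\end{remark}

The heart of the proof of Theorem \ref{intro:free} is a statement in invariant theory. We call a power series \emph{invariant} if it is annihilated by the vector fields of the group action.

\begin{theorem} \label{intro:invariants}
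There are an algebraic action of $\Ga^{6}$ on $V = \Aff^{19}$ fixing the origin, an invariant coordinate $x_{1}$, and a rational function $I$ on $V$ which is regular at the origin, such that:
\begin{enumerate}
\item $I$ is congruent modulo $x_{1}$ to an invariant formal power series, and
\item $I$ is not congruent modulo $x_{1}$ to any invariant convergent power series.
\end{enumerate}
\end{theorem}

The action is a one-parameter family of the actions introduced by Nagata for Hilbert's fourteenth problem (\cite{Nag60}), in the nine-point form considered in \cite{Ste97} and \cite{Tot08}. We use the dictionary of \cite{Nag60} and \cite{Muk04} between invariants and plane curves with prescribed multiplicities, together with the classical fact that extra curves (Halphen pencils) appear at torsion configurations. Our base configuration is not torsion, so there is no formal obstruction. It is however a limit of torsion configurations, and each of these obstructs convergence.

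To pass from Theorem \ref{intro:invariants} to Theorem \ref{intro:free} we twist $V$ by a torsor over a neighborhood of a line in $\PP^{2}$. The torsor is trivial on the line itself, in the manner of Ward's twistor construction (\cite{War77}). The functions near the resulting curve are exactly the invariants of the action. The two varieties in Theorem \ref{intro:free} are compactifications of two affine line bundles over this twist.

\section{Background}

We work over $\CC$. Unless we say otherwise, neighborhoods are taken in the analytic topology. By \cite{Hir64}, every smooth quasi-projective variety over a field of characteristic $0$ is a Zariski open subset of a smooth projective variety over the same field. It therefore suffices to construct our examples with $X_{i}$ smooth and quasi-projective and with $A_{i}$ complete. An isomorphism of formal schemes induces compatible isomorphisms of the analytic infinitesimal neighborhoods, so we may verify formal equivalence algebraically.

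\subsection{Functions near a submanifold}

We will tell neighborhoods apart by counting independent holomorphic functions.

\begin{definition}
Let $A$ be a compact connected submanifold of a complex manifold $X$. A holomorphic function $h$ defined near $A$ and vanishing on $A$ has a differential $dh \in H^{0}(A,N_{A/X}^{\vee})$. We denote by $\rho(X,A)$ the dimension of the space of all such differentials.
\end{definition}

The number $\rho(X,A)$ depends only on the analytic equivalence class of the pair. Furthermore
\begin{equation} \label{eq:product}
\rho(X \times \PP^{1}, A \times \{0\}) = \rho(X,A) + 1.
\end{equation}
Indeed, the conormal bundle acquires a summand $\OO_{A}$, whose sections are realized by the multiples of the coordinate on $\PP^{1}$. The other component of $dh$ is the differential of the restriction of $h$ to $X \times \{0\}$.

\subsection{Affine line bundles}

\begin{construction} \label{cons:torsor}
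Let $Y$ be a smooth quasi-projective variety, let $D \subset Y$ be a smooth divisor, and let $I \in H^{0}(D,\OO_{Y}(D)|_{D})$. Consider the exact sequence
\begin{equation} \label{eq:restriction}
0 \to \OO_{Y} \to \OO_{Y}(D) \to \OO_{Y}(D)|_{D} \to 0.
\end{equation}
We call a local section of $\OO_{Y}(D)$ mapping to $I$ an \emph{extension} of $I$. The extensions form a torsor under $\OO_{Y}$, and we let $Y_{I} \to Y$ be the corresponding affine line bundle. This is a smooth quasi-projective variety. Its algebraic, holomorphic and formal sections are respectively the algebraic, holomorphic and formal extensions of $I$.
\end{construction}

\begin{lemma} \label{lemm:torsor}
In the setting of Construction \ref{cons:torsor}, let $A \subset Y$ be a smooth complete curve. Suppose that $I$ has an extension over the formal completion of $Y$ along $A$, and let $A_{I} \subset Y_{I}$ be the image of $A$ under this formal section.
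\begin{enumerate}
\item There is a formal equivalence between $(Y_{I},A_{I})$ and $(Y \times \Aff^{1}, A \times \{0\})$ which commutes with the projections to $Y$.
\item Suppose $h$ is a holomorphic function near $A_{I}$ which vanishes on $A_{I}$, and whose derivative along the fibers of $Y_{I} \to Y$ is nowhere zero on $A_{I}$. Then $I$ has a holomorphic extension to a neighborhood of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A torsor with a section is trivial. Apply this over the formal completion of $Y$, and then complete along $A \times \{0\}$.

(2) The projection $\{h=0\} \to Y$ is a local biholomorphism along $A_{I}$ and is injective on the compact set $A_{I}$. It is thus a biholomorphism from a neighborhood of $A_{I}$ in $\{h=0\}$ to a neighborhood of $A$. Its inverse is a holomorphic section.
\end{proof}

\subsection{Nine points on a nodal cubic} \label{sect:cubic}

Let $F = z_{0}z_{1}z_{2} + z_{0}^{3} - z_{1}^{3}$. The cubic $\{F=0\} \subset \PP^{2}$ is irreducible, and its smooth locus is parametrized by
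\begin{equation*}
\gamma(\tau) = (\tau, \tau^{2}, \tau^{3}-1), \qquad \tau \in \CC^{\times}.
\end{equation*}
Let $\Phi$ be a form of degree $d$. Then $P(\tau) = \Phi(\gamma(\tau))$ is a polynomial of degree at most $3d$. Its constant term is $\Phi(0,0,-1)$ and its coefficient of $\tau^{3d}$ is $\Phi(0,0,1)$. Thus
\begin{equation} \label{eq:node}
P(0) = (-1)^{d} \cdot (\text{coefficient of } \tau^{3d} \text{ in } P).
\end{equation}
In particular, three distinct points $\gamma(\tau), \gamma(\tau'), \gamma(\tau'')$ can only be collinear if $\tau\tau'\tau'' = 1$. The next lemma is classical, and we include the short proof.

\begin{lemma} \label{lemm:ninepoints}
Let $\tau_{1},\ldots,\tau_{9} \in \CC^{\times}$ be distinct. Set $p_{i} = \gamma(\tau_{i})$ and $q = \tau_{1} \cdots \tau_{9}$. Let $m \geq 1$ and let $\Phi$ be a form of degree $3m$.
\begin{enumerate}
\item Suppose that $q$ is not a root of unity. If $\Phi$ has multiplicity at least $m$ at every $p_{i}$, then $\Phi$ is a scalar multiple of $F^{m}$.
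\item Suppose that $q^{m} = 1$. If $\Phi$ has multiplicity at least $m-1$ at $p_{1}$ and at least $m$ at $p_{2},\ldots,p_{9}$, then $\Phi(\gamma(\tau))$ vanishes to order at least $m$ at $\tau_{1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $P(\tau) = \Phi(\gamma(\tau))$ and let $\alpha$ be its coefficient of $\tau^{9m}$, so that $P(0) = (-1)^{m}\alpha$ by \eqref{eq:node}. Put $Q(\tau) = \prod_{i} (\tau - \tau_{i})^{m}$, so that $Q(0) = (-1)^{m}q^{m}$.

(1) Since $Q$ divides $P$ we have $P = \alpha Q$. Evaluating at $0$ gives $\alpha(q^{m}-1) = 0$. Hence $P = 0$ and $F$ divides $\Phi$. As the cubic is smooth at each $p_{i}$, the quotient has multiplicity at least $m-1$ at these points. We conclude by induction on $m$.

(2) The polynomial $P - \alpha Q$ has degree less than $9m$. It has at least $9m-1$ zeros among the $\tau_{i}$, counted with multiplicity, and it vanishes at $0$ because $q^{m} = 1$. Therefore $P = \alpha Q$.
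\end{proof}

\section{Extending invariants} \label{sect:invariants}

In this section we prove Theorem \ref{intro:invariants}. Its two assertions are Propositions \ref{prop:formal} and \ref{prop:divergent}.

\begin{construction} \label{cons:action}
Let $q_{0} = (3+4\sqrt{-1})/5$. This number has absolute value $1$. It is not an algebraic integer, so it is not a root of unity. Let $V = \Aff^{19}$ have coordinates $\epsilon, x_{1},\ldots,x_{9}, y_{1},\ldots,y_{9}$. Set
\begin{equation*}
\tau_{1} = \frac{q_{0}+\epsilon}{9!}, \qquad \tau_{i} = i \quad (2 \leq i \leq 9), \qquad p_{i} = \gamma(\tau_{i}) \in \CC[\epsilon]^{3}.
\end{equation*}
For small $\epsilon$ the $\tau_{i}$ are distinct and non-zero, and their product is $q_{0}+\epsilon$.

Any three of $p_{2},\ldots,p_{9}$ are linearly independent by Section \ref{sect:cubic}. So for $1 \leq j \leq 6$ we can write $p_{j} = \sum_{k=7}^{9} c_{jk}p_{k}$ with $c_{jk} \in \CC[\epsilon]$, and $c_{jk}$ is a non-zero constant when $j \geq 2$. The derivations
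\begin{equation*}
\xi_{j} = x_{j}\frac{\partial}{\partial y_{j}} - \sum_{k=7}^{9} c_{jk}\, x_{k} \frac{\partial}{\partial y_{k}} \qquad (1 \leq j \leq 6)
\end{equation*}
commute and are locally nilpotent. They generate an action of $G = \Ga^{6}$ on $V$ which preserves $\epsilon$ and is linear in $(x,y)$. The $x_{i}$ are invariant, and so are the three components of the rational map
\begin{equation*}
z = \sum_{i=1}^{9} u_{i}p_{i}, \qquad \text{where } u_{i} = y_{i}/x_{i}.
\end{equation*}

Let $\ell$ be the linear form $z_{1} - \tau_{1}z_{0}$. It satisfies $\ell(\gamma(\tau)) = \tau(\tau-\tau_{1})$, and in particular $\ell(p_{1}) = 0$. With $\Pi = x_{2} \cdots x_{9}$ we define
\begin{equation*}
a = y_{1}^{3}\,\Pi^{2}, \qquad b = y_{1}^{2}\,\Pi^{2}\,\ell(z), \qquad I = \frac{a}{1-b} = \sum_{m \geq 1} y_{1}^{2m+1}\,\Pi^{2m}\,\ell(z)^{m-1}.
\end{equation*}
Since $\ell(z)$ does not involve $u_{1}$, the function $b$ is a polynomial, and it vanishes at the origin. Since $y_{1}$ is invariant modulo $x_{1}$, the restrictions of $a$, $b$ and $I$ to the hyperplane $\{x_{1} = 0\}$ are invariant.
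\end{construction}

We will repeatedly use the following elementary fact. A form $\Phi$ of degree $d$ has multiplicity at least $\mu$ at $p \in \CC^{3} \setminus \{0\}$ if and only if $\Phi(up+z')$ has degree at most $d-\mu$ in $u$ for all $z' \in \CC^{3}$.

\begin{proposition} \label{prop:formal}
There is an invariant series $\widehat{I} \in \CC[[\epsilon,x,y]]$ such that $\widehat{I} \equiv I \pmod{x_{1}}$. It can be chosen to vanish to order at least $19$ in the variables $(x,y)$.
\end{proposition}

\begin{proof}
Fix $m \geq 1$. Work in the chart $z_{0} \neq 0$, and consider the linear map sending a form of degree $3m$ to its Taylor polynomials of degree $m-1$ at the nine points $p_{i}$. The entries of its matrix are rational functions of $\epsilon$ which are regular at $0$. The target has dimension $9\binom{m+1}{2}$ and the source has dimension
\begin{equation*}
\binom{3m+2}{2} = 9\binom{m+1}{2} + 1.
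\end{equation*}
At $\epsilon = 0$ the kernel is one-dimensional by Lemma \ref{lemm:ninepoints}.(1). Hence the map is surjective at $\epsilon = 0$, and so it is surjective over $\CC[[\epsilon]]$.

We may therefore choose a form $\Phi_{m}$ of degree $3m$ with coefficients in $\CC[[\epsilon]]$ such that $\Phi_{m}$ has multiplicity at least $m$ at $p_{2},\ldots,p_{9}$ and
\begin{equation*}
\Phi_{m} - (z_{0}/\tau_{1})^{2m+1}\ell^{m-1}
\end{equation*}
has multiplicity at least $m$ at $p_{1}$. As a polynomial in $u_{1},\ldots,u_{9}$, the function $\Phi_{m}(z)$ has degree at most $2m$ in each of $u_{2},\ldots,u_{9}$. It has degree at most $2m+1$ in $u_{1}$, and the coefficient of $u_{1}^{2m+1}$ is $\ell(z)^{m-1}$. It follows that
\begin{equation*}
I_{m} = x_{1}^{2m+1}\,\Pi^{2m}\,\Phi_{m}(z)
\end{equation*}
is an invariant element of $\CC[[\epsilon]][x,y]$ which is congruent to $y_{1}^{2m+1}\Pi^{2m}\ell(z)^{m-1}$ modulo $x_{1}$. It is homogeneous of degree $18m+1$ in $(x,y)$. Thus $\widehat{I} = \sum_{m \geq 1} I_{m}$ is a well-defined series with the required properties.
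\end{proof}

\begin{proposition} \label{prop:divergent}
There is no invariant convergent series $J \in \CC\{\epsilon,x,y\}$ with $J \equiv I \pmod{x_{1}}$.
\end{proposition}

\begin{proof}
Suppose that $J$ is such a series, and choose a small polydisc on which $I$ and $J$ converge. The roots of unity are dense in the unit circle. So we can find an arbitrarily small value of $\epsilon$ and an integer $m \geq 1$ such that $(q_{0}+\epsilon)^{m} = 1$. We fix this value of $\epsilon$ and regard $I$ and $J$ as power series in $(x,y)$.

Grade the monomials in $(x,y)$ by their degree in each of the nine pairs $(x_{i},y_{i})$ and by their total degree in $y$. Every $\xi_{j}$ preserves the first nine degrees and lowers the last by one. Consequently each homogeneous component of $J$ is invariant. Let $J_{m}$ be the component of multidegree $(2m+1,2m,\ldots,2m;3m)$. The corresponding component of $I$ is $ab^{m-1}$, so
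\begin{equation} \label{eq:component}
J_{m} \equiv y_{1}^{2m+1}\,\Pi^{2m}\,\ell(z)^{m-1} \pmod{x_{1}}.
\end{equation}

Write $J_{m} = x_{1}^{2m+1}\Pi^{2m}\Psi(u_{1},\ldots,u_{9})$. Here $\Psi$ is a homogeneous polynomial of degree $3m$, of degree at most $2m+1$ in $u_{1}$ and at most $2m$ in each other variable. The invariance of $J_{m}$ says that $\Psi$ is constant along the six-dimensional kernel of the map $u \mapsto \sum u_{i}p_{i}$. Hence $\Psi = \Phi(z)$ for a form $\Phi$ of degree $3m$ on $\CC^{3}$.

Any eight of the $p_{i}$ span $\CC^{3}$. The degree bounds therefore show that $\Phi$ has multiplicity at least $m-1$ at $p_{1}$ and at least $m$ at the other points. Moreover, \eqref{eq:component} shows that the coefficient of $u^{2m+1}$ in $\Phi(up_{1}+z')$ is $\ell(z')^{m-1}$. By homogeneity,
\begin{equation*}
\Phi(p_{1}+z') = \ell(z')^{m-1} + O(|z'|^{m}).
\end{equation*}
Substituting $z' = \gamma(\tau) - p_{1}$, we find that $\Phi(\gamma(\tau))$ vanishes to order exactly $m-1$ at $\tau_{1}$. This contradicts Lemma \ref{lemm:ninepoints}.(2).
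\end{proof}

\section{Constructing neighborhoods of free curves} \label{sect:neighborhoods}

We now encode the action of $G$ in the neighborhood of a rational curve. We keep the notation of Construction \ref{cons:action} and write $v = (\epsilon,x,y)$ for a point of $V$.

\begin{construction} \label{cons:twist}
Let $Z$ be the total space of $\OO_{\PP^{1}}(1)$. It is covered by two affine planes with coordinates $(\zeta,w)$ and $(\zeta',w') = (1/\zeta, w/\zeta)$. On their intersection define a morphism to $G$ by
\begin{equation*}
\theta(\zeta,w) = \zeta^{-1}\,(w^{2},w^{3},w^{4},w^{5},w^{6},w^{7}).
\end{equation*}
Glue two copies of $\Aff^{2} \times V$ by the rule $v' = \theta(\zeta,w) \cdot v$. The result $\overline{Y}$ is a vector bundle of rank $18$ over $Z \times \Aff^{1}$, and so is a smooth quasi-projective rational variety of dimension $21$.

The invariant coordinate $x_{1}$ is a regular function on $\overline{Y}$, and $a$ and $b$ define regular functions on the divisor $\{x_{1} = 0\}$. Set
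\begin{equation*}
Y = \overline{Y} \setminus \{x_{1} = 0, \ b = 1\}, \qquad D = \{x_{1} = 0\} \subset Y, \qquad A = \{w = 0, \ v = 0\} \cong \PP^{1}.
\end{equation*}
We use $x_{1}$ to trivialize $\OO_{Y}(D)$, so that the first map in \eqref{eq:restriction} becomes multiplication by $x_{1}$. Then $I = a/(1-b)$ is a section of $\OO_{Y}(D)|_{D}$, and Construction \ref{cons:torsor} gives an affine line bundle $Y_{I} \to Y$.
\end{construction}

We describe $Y_{I}$ near the preimage of $A$. In the first chart every extension of $I$ can be written as $I(v) + x_{1}\sigma$, and we take $\sigma$ as the fiber coordinate. In the second chart we write it as $I(v') + x_{1}\sigma'$. Put $\eta = (v,\sigma)$. The transition rule is then $\eta' = \theta(\zeta,w) \cdot \eta$, where $t \in G$ acts on the germ of $V \times \Aff^{1}$ at the origin by
\begin{equation} \label{eq:action}
t \cdot (v,\sigma) = \left( t \cdot v, \ \sigma - \frac{I(t \cdot v) - I(v)}{x_{1}} \right).
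\end{equation}
The fraction is regular at the origin because $I$ is invariant modulo $x_{1}$. This action is generated by the commuting vector fields
\begin{equation*}
\widetilde{\xi}_{j} = \xi_{j} - \frac{\xi_{j}I}{x_{1}} \frac{\partial}{\partial \sigma}.
\end{equation*}

\begin{lemma} \label{lemm:functions}
Let $h$ be a holomorphic function on a neighborhood of the curve $\{w = 0, \ \eta = 0\}$ in $Y_{I}$. Then near this curve $h = f(\eta)$, where $f$ is a convergent power series annihilated by $\widetilde{\xi}_{1},\ldots,\widetilde{\xi}_{6}$.
\end{lemma}

\begin{proof}
Expand $h$ in the two charts as
\begin{equation} \label{eq:expansion}
\sum_{k \geq 0} w^{k} f_{k}(\zeta,\eta) = \sum_{k \geq 0} w^{k}\zeta^{-k} g_{k}\bigl(\zeta^{-1}, \theta(\zeta,w) \cdot \eta\bigr).
\end{equation}
Here $f_{k}$ and $g_{k}$ are power series in their second argument, with coefficients that are entire functions of the first. Setting $w = 0$ and applying Liouville's theorem, we see that $f_{0} = g_{0} = f(\eta)$ does not depend on $\zeta$. The series $f$ converges, since it is the restriction of $h$ to $\{\zeta = w = 0\}$.

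Put $\widetilde{\xi}_{j} = 0$ for $j = 0$ and for $j > 6$. We show by induction on $k \geq 1$ that $f_{k} = g_{k} = 0$ and $\widetilde{\xi}_{k-1}f = 0$. Assume this for all smaller positive values of $k$. Because the vector fields commute, Taylor's formula gives
\begin{equation*}
f(\theta(\zeta,w) \cdot \eta) = \exp\Bigl( \zeta^{-1} \sum_{j} w^{j+1}\widetilde{\xi}_{j} \Bigr) f = f + \zeta^{-1}w^{k}\,\widetilde{\xi}_{k-1}f + O(w^{k+1}).
\end{equation*}
Comparing the coefficients of $w^{k}$ in \eqref{eq:expansion}, we obtain
\begin{equation*}
f_{k}(\zeta,\eta) = \zeta^{-1}\,\widetilde{\xi}_{k-1}f + \zeta^{-k}g_{k}(\zeta^{-1},\eta).
\end{equation*}
The left side involves only non-negative powers of $\zeta$, and the last term involves only exponents at most $-k$. The middle term is zero when $k = 1$, and when $k \geq 2$ its exponent $-1$ lies in neither range. So all three terms vanish.
\end{proof}

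\section{Main results}

\subsection{Free rational curves}

\begin{proof}[Proof of Theorem \ref{intro:free}]
By \eqref{eq:product} and by taking products with copies of $\PP^{1}$, it suffices to find an example with $n = 22$ in which the two pairs have different values of $\rho$. Let $Y$, $A$ and $I$ be as in Construction \ref{cons:twist}. Let $X_{0}$ and $X_{1}$ be smooth projective compactifications of $Y \times \Aff^{1}$ and $Y_{I}$. Both are rational varieties of dimension $22$. Set
\begin{equation*}
A_{0} = A \times \{0\}, \qquad A_{1} = \{w = 0, \ \eta = 0\}.
\end{equation*}
All of these varieties can be defined over $\QQ(\sqrt{-1})$.

(1) The morphism $\theta$ vanishes along $w = 0$, and $G$ fixes the origin. Along either curve the transition matrix of the conormal bundle is therefore $\mathrm{diag}(\zeta^{-1},1,\ldots,1)$. Both normal bundles are thus $\OO(1) \oplus \OO^{\oplus 20}$.

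(2) Let $\widehat{I}$ be the series of Proposition \ref{prop:formal}. Since it is invariant, the expressions $\widehat{I}(v)$ and $\widehat{I}(v')$ glue to a function on the formal completion of $Y$ along $A$. This function is an extension of $I$. The corresponding formal section of $Y_{I}$ is $\sigma = (\widehat{I}-I)/x_{1}$, which vanishes at $v = 0$. So it maps $A$ onto $A_{1}$, and Lemma \ref{lemm:torsor}.(1) applies.

(3) The functions $\epsilon, x_{1},\ldots,x_{9}$ and the coordinate on $\Aff^{1}$ vanish on $A_{0}$ and have independent differentials. Hence $\rho(X_{0},A_{0}) \geq 11$. We will show that $\rho(X_{1},A_{1}) \leq 10$.

Let $h$ be a holomorphic function near $A_{1}$ which vanishes on $A_{1}$. By Lemma \ref{lemm:functions} we have $h = f(\eta)$ with $\widetilde{\xi}_{j}f = 0$ for all $j$. Write the linear part of $f$ as
\begin{equation*}
\alpha_{0}\epsilon + \sum_{i=1}^{9} \alpha_{i}x_{i} + \sum_{i=1}^{9} \beta_{i}y_{i} + \lambda\sigma.
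\end{equation*}
The function $(\xi_{j}I)/x_{1}$ vanishes to order at least $18$ at the origin. The linear part of the equation $\widetilde{\xi}_{j}f = 0$ is therefore
\begin{equation*}
\beta_{j}x_{j} - \sum_{k=7}^{9} c_{jk}(0)\,\beta_{k}x_{k} = 0 \qquad (1 \leq j \leq 6).
\end{equation*}
Since the constants $c_{2k}$ are non-zero, every $\beta_{i}$ vanishes.

Suppose that $\lambda \neq 0$. By the implicit function theorem $\{f = 0\}$ is the graph $\sigma = g(v)$ of a convergent series $g$. Each $\widetilde{\xi}_{j}$ is tangent to this graph, which means that $\xi_{j}g = -(\xi_{j}I)/x_{1}$. But then $J = I + x_{1}g$ is an invariant convergent series congruent to $I$ modulo $x_{1}$, contradicting Proposition \ref{prop:divergent}.

Thus $dh$ lies in the span of $d\epsilon, dx_{1},\ldots,dx_{9}$, and $\rho(X_{1},A_{1}) \leq 10$.
\end{proof}

\begin{remark}
The proof also shows that the holomorphic functions near a free rational curve on a projective variety need not be dense in the formal functions. The formal function $\sigma - (\widehat{I}-I)/x_{1}$ along $A_{1}$ cannot be approximated even to first order. The phenomenon is confined to special members of the family of curves, as it must be by \cite{Hwa19}: a general deformation of $A$ is disjoint from $D$, and $Y_{I}$ is algebraically trivial over $Y \setminus D$.
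\end{remark}

\subsection{Elliptic curves on threefolds}

For Theorem \ref{intro:threefold} we apply Construction \ref{cons:torsor} to the ruled surface of Serre's example. The neighborhoods formally equivalent to that surface exhibit a Stokes phenomenon, which is analyzed in \cite{LTV}. Here the source of divergence is the difference equation of the trigamma function.

\begin{proof}[Proof of Theorem \ref{intro:threefold}]
Fix $\omega$ in the upper half plane and let $E = \CC/(\mathbb{Z} + \mathbb{Z}\omega)$. Let $S$ be the quotient of $\CC \times \PP^{1}$ by the maps
\begin{equation*}
(z,y) \mapsto (z+1,y), \qquad (z,y) \mapsto (z+\omega,y+1).
\end{equation*}
This is a $\PP^{1}$-bundle over $E$, and so it is projective. The section $A = \{y = \infty\}$ has local equation $t = 1/y$. The second map sends $t$ to $t/(1+t)$, so $A$ has trivial normal bundle.

Let $Y$ be the complement in $S$ of the image of $(0,0)$, and let $D \subset Y$ be the fiber over $z = 0$. Taking the residue in $z$ trivializes $\OO_{Y}(D)|_{D}$. We let $I = y^{-2}$, so that an extension of $I$ is a meromorphic function with at most a simple pole along $D$, with residue $y^{-2}$, and with no other poles.

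\textbf{Step 1:} We show that $I$ has a formal extension along $A$. Let $\fa$ be the ideal sheaf of $A$. The sheaf $\fa^{m}/\fa^{m+1} \cong \OO_{A}$ is generated by $t^{m}$. For $m \geq 1$ consider the connecting map
\begin{equation*}
\delta_{m}: H^{0}(\fa^{m}/\fa^{m+1}) \to H^{1}(\fa^{m+1}/\fa^{m+2}).
\end{equation*}
It sends $t^{m}$ to $-mt^{m+1}$ times the class of the cocycle $1 \mapsto 0$, $\omega \mapsto 1$. This class is non-zero in $H^{1}(E,\OO_{E})$. Indeed, an entire function with these increments would have doubly periodic derivative, hence would be affine, and no affine function has these increments. Since both spaces are one-dimensional, $\delta_{m}$ is an isomorphism.

The curves $A$ and $D$ meet transversally and $I \equiv 0$ modulo $\fa^{2}$. So the zero function defines a section of $Y_{I}$ modulo $\fa^{2}$. Given a section modulo $\fa^{m}$ with $m \geq 2$, the obstruction to lifting it modulo $\fa^{m+1}$ lies in $H^{1}(\fa^{m}/\fa^{m+1})$. Adding an element of $H^{0}(\fa^{m-1}/\fa^{m})$ to the section changes the obstruction by the image of that element under $\delta_{m-1}$. We can thus lift the section after a correction which leaves it unchanged modulo $\fa^{m-1}$. In the limit we obtain a formal section.

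\textbf{Step 2:} We show that $I$ has no holomorphic extension near $A$. Suppose that $f(z,y)$ is one. Put $z_{0} = -(1+\omega)/2$ and
\begin{equation*}
\varphi(y) = \int_{z_{0}}^{z_{0}+1} f(z,y)\,dz.
\end{equation*}
This function is holomorphic near $y = \infty$. We have $f(z+1,y) = f(z,y)$ and $f(z+\omega,y) = f(z,y-1)$. Integrating over the boundary of the period parallelogram centered at $0$ gives, for large $|y|$,
\begin{equation*}
\varphi(y) - \varphi(y-1) = 2\pi\sqrt{-1}\; y^{-2}.
\end{equation*}
When the imaginary part of $y$ is large we can sum this identity to get
\begin{equation*}
\varphi(y) - \varphi(\infty) = 2\pi\sqrt{-1} \sum_{j \geq 0} (y-j)^{-2}.
\end{equation*}
The right side is meromorphic on $\CC$ and has a pole at every non-negative integer. By the identity theorem this contradicts the holomorphy of $\varphi$ near $\infty$.

\textbf{Step 3:} Let $X_{0}$ and $X_{1}$ be smooth projective compactifications of $Y \times \Aff^{1}$ and $Y_{I}$. Set $A_{0} = A \times \{0\}$ and $A_{1} = A_{I}$. The two pairs are formally equivalent by Step 1 and Lemma \ref{lemm:torsor}.(1). In particular both normal bundles are trivial. The coordinate $s$ on $\Aff^{1}$ shows that $\rho(X_{0},A_{0}) \geq 1$.

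Let $h$ be a holomorphic function near $A_{1}$ which vanishes on $A_{1}$. Using the formal equivalence, write $dh = \alpha\,dt + \lambda\,ds$ with constants $\alpha$ and $\lambda$. The restriction of $h$ to the formal surface $\{s = 0\}$ is a formal function with leading term $\alpha t$. Since $\delta_{1}$ is injective, $\alpha = 0$. By Step 2 and Lemma \ref{lemm:torsor}.(2) we also have $\lambda = 0$. Thus $\rho(X_{1},A_{1}) = 0$, and the pairs are not analytically equivalent.
\end{proof}

\end{document}
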